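\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\risk}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cost}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bphi}{\bar{\varphi}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Group synchronization on grids\\ has no information-computation gap}
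\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of estimating elements $\theta_u$ of a compact group $G$, attached to the vertices of a large box in $\Z^d$, from noisy measurements of $\theta_u\theta_v^{-1}$ along the edges. On amenable graphs, local algorithms are known to be optimal once a small positive fraction of the labels is revealed. Without revealed labels, information has to be carried across the whole box, and efficient algorithms were known to do so only when the noise is weak.

Can this be done efficiently whenever it can be done at all?

We prove that it can. For every compact matrix group with Gaussian noise in dimension $d\ge3$, and for every finite group with Gaussian or outlier noise in dimension $d\ge2$, a linear-time algorithm with no side information comes arbitrarily close to the Bayes risk, at all but countably many noise levels. The thresholds for efficient recovery, for recovery by any method, and for information flow from a boundary at infinity coincide. For $G=\Z_2$ this proves a conjecture of El Alaoui. The main step is an analogue of the Grimmett--Marstrand theorem on the Nishimori line. Its proof uses no correlation inequality, and applies to continuous and non-abelian groups.
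\end{abstract}

\section{Introduction}

Many estimation problems on complete or random graphs appear to have a hard phase, in which the data determine the signal but no efficient algorithm finds it. It is natural to expect that this cannot happen in finite dimension. El Alaoui and Montanari \cite{EM19} proved a theorem of this kind for amenable graphs, assuming that a positive fraction of the unknowns is revealed. That assumption makes the problem local, since each vertex can be compared with revealed vertices nearby. In a synchronization problem the task is to compare vertices that are far apart, so revealing labels removes the main difficulty. In this paper we solve the problem on grids with no side information.

Let $G$ be a compact group of unitary matrices, possibly finite, and let $(\theta_u)_{u\in\Z^d}$ be i.i.d.\ Haar distributed on $G$. On each edge $(u,v)$ of the grid we observe
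\begin{equation}
Y_{uv}=\theta_uZ_{uv}\theta_v^{-1},
\end{equation}
where the $Z_{uv}$ are i.i.d.\ with law $P_t$ and independent of $\theta$. We set $Y_{vu}=Y_{uv}^*$. We refer to the signal strength $t$ as the \emph{level}, and consider the two standard noise models.
\begin{description}
\item[Gaussian noise.] $Z=\sqrt t\,I+W$, where $W$ has i.i.d.\ standard complex Gaussian entries and $t>0$.
\item[Outlier noise.] $G$ is finite and $t\in(0,1)$. With probability $t$ we have $Z=I$, and otherwise $Z$ is uniform on $G$.
\end{description}
\emph{Throughout, we assume that $d\ge3$, or that $d=2$ and $G$ is finite.} For continuous groups in the plane one expects no recovery at any noise level, and this is proved for $SO(2)$ in \cite{AMM18}.

The data are unchanged if all the labels are multiplied on the right by a common element, so only functions of $\theta_u\theta_v^{-1}$ can be estimated. By the Peter--Weyl theorem it is enough to treat one nontrivial irreducible unitary representation $\rho$ at a time (see Corollary~\ref{cor:general}). Let $\|\cdot\|$ be the Frobenius norm, normalized so that $\|I\|=1$, and let $\Lambda_n=[-n,n]^d\cap\Z^d$. The risk of an estimator $\widehat X$ based on the observations in $\Lambda_n$ is
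\begin{equation}
\risk_n(\widehat X):=\frac1{|\Lambda_n|^2}\sum_{u,v\in\Lambda_n}\E\big\|\rho(\theta_u\theta_v^{-1})-\widehat X_{uv}\big\|^2 .
\end{equation}
The zero estimator has risk $1$. We write $\risk_n^{\rm Bayes}$ for the minimal risk.

No formula for $\risk_n^{\rm Bayes}$ is to be expected. We compare it with the accuracy available to a statistician who is told all the labels outside a large box:
\begin{equation}
q^R(t):=\E\big\|\E[\rho(\theta_0)\mid Y,\theta_{\Z^d\setminus\Lambda_R}]\big\|^2,\qquad q(t):=\lim_{R\to\infty}q^R(t).
\end{equation}
The limit is decreasing in $R$, and $q$ is nondecreasing in $t$. We denote its left limit by $q(t-)$.

Abbe, Massouli\'e, Montanari, Sly and Srivastava \cite{AMM18} proved that recovery is possible when the noise is weak and impossible when it is strong. This leaves the following question, raised explicitly in \cite{El21}:
\begin{center}
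\emph{Can synchronization on $\Z^d$ be performed efficiently up to its statistical limits?}
\end{center}
Our main result, proved in Section~\ref{sec:results}, gives a positive answer.

\begin{mainthm}\label{thm:A}
For every level $t$, the following hold.
\begin{enumerate}
\item[(a)] $\liminf_n\risk_n^{\rm Bayes}\ge1-q(t)^2$. This remains true if each label is revealed independently with a probability tending to zero.
\item[(b)] For every $\eta>0$ there is a randomized algorithm which uses only the edge observations in $\Lambda_n$, runs in time $O(|\Lambda_n|)$, and outputs matrices $(\widehat m_u)$ such that $\widehat X_{uv}=\widehat m_u\widehat m_v^*$ satisfies
\[
\limsup_{n\to\infty}\risk_n(\widehat X)\le1-q(t-)^2+\eta .
\]
\end{enumerate}
In particular, for all but countably many $t$, the Bayes risk converges to $1-q(t)^2$ and is approached arbitrarily closely in linear time.
\end{mainthm}

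The algorithm knows the model. A computation of bounded size, such as sampling the posterior in a box of fixed size, counts as $O(1)$ operations. The implied constant depends on the model and on $\eta$, and we do not estimate it. The theorem rests on, and leads to, the following contributions.

\begin{description}
\item[A finite-size criterion.] The condition $q(t)>0$ only says that information arrives from a revealed boundary at infinity. We show that, at any higher level, the data in a finite box suffice to synchronize regions whose distance is comparable to the side of the box (Theorem~\ref{thm:B}).

\item[Stiffness throughout the ordered phase.] Two labelings that both explain the data cannot be slowly twisted with respect to each other (Proposition~\ref{prop:stiff}). For a finite group this excludes cheap domain walls. For a continuous group the twist can be spread so thinly that no local test detects it. We exclude both possibilities by showing that a cheap twist at one scale yields a cheap twist at a smaller scale.

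\item[A single threshold.] Efficient recovery in a box, recovery from all the data on $\Z^d$, and positivity of $q$ begin at the same level (Theorem~\ref{thm:C}). For $\Z_2$ this includes the equality of thresholds conjectured in \cite{El21}.
\end{description}

\section{Related literature}

On the complete graph, information-computation gaps for group synchronization were predicted in \cite{PWBM16}, and are supported by low-degree lower bounds \cite{KBK24}. For $\Z_q$ with outlier noise on random regular graphs, a gap for local algorithms is proved in \cite{EM19}. Theorem~\ref{thm:A} shows that the same observation models have no gap on grids.

Synchronization on grids was introduced in \cite{AMM18}. For weak noise, that paper gives an estimator in $d\ge3$ that averages over the unpredictable paths of \cite{BPP98}, and a multiscale algorithm for $\Z_2$ in $d=2$. Garban and Spencer \cite{GS21} used the first method to prove continuous symmetry breaking at low temperature. Sharper impossibility bounds were obtained in \cite{AB18,PW18}. None of these results reaches the threshold.

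The closest work is that of El Alaoui \cite{El21}, on $\Z_2$. It reaches a threshold defined through weak long-range side information. The algorithm uses such side information, and its analysis is conditional on a regularity assumption for a spin glass free energy. Our algorithm follows the same outline: sample the posterior in blocks, obtain a renormalized problem with weak noise, and solve that problem hierarchically. The difficulty is to prove that the renormalized noise is weak.

Theorem~\ref{thm:B} plays the role that the theorem of Grimmett and Marstrand \cite{GM90} plays in percolation. See \cite{Bod05} for the Ising ferromagnet and \cite{DER26} for a recent new proof. As in those works, we give up a small amount of the parameter to gain a robust statement. Their arguments rely on positive association and on clusters, neither of which is available here. We use information inequalities instead. Lemma~\ref{lem:frames} adapts the boundary-versus-volume argument of \cite{EM19}. Lemma~\ref{lem:pin} ends with the pinning argument of \cite{Mon08,RT12}. Lemma~\ref{lem:noise} builds on the transportation methods of Marton \cite{Mar86} and Talagrand \cite{Tal96}.

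\section{Background}

\subsection{Examples}

\noindent{\bf $\Z_q$--synchronization.} Take for $G$ the $q$-th roots of unity, with outlier noise. This is the model of \cite{EM19}. For $q=2$ each sign is flipped with probability $(1-t)/2$, and the posterior is the $\pm J$ Ising model on the Nishimori line.

\medskip
\noindent{\bf Phases and rotations.} Take $G=U(1)$, $SO(3)$ or $O(k)$, with Gaussian noise. For real groups the imaginary parts carry no information, so real Gaussian noise is covered. Measurements in several frequencies correspond to a block-diagonal embedding of $G$.

\subsection{Gauge symmetry and degradation}

For a field $g=(g_u)$ of group elements, write $(g\cdot Y)_{uv}=g_uY_{uv}g_v^{-1}$. Thus $Y=\theta\cdot Z$. Replacing $Y$ by $g\cdot Y$ transforms the posterior by $\theta\mapsto g\theta$. The posterior is also invariant under $\theta\mapsto\theta h$ for a constant $h\in G$.

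For $s<t$, observations of level $t$ can be \emph{degraded} to level $s$ by a kernel $T_{t\to s}$ that acts independently on each edge. For Gaussian noise it maps $y$ to $\sqrt{s/t}\,y+\sqrt{1-s/t}\,W$. For outlier noise it keeps $y$ with probability $s/t$, and otherwise replaces it by a uniform element. These kernels compose consistently and commute with $Y\mapsto g\cdot Y$.

Let $m_u(\theta,Y)=\E[\rho(\theta_u)\mid Y,\theta_{\Z^d\setminus(u+\Lambda_R)}]$. The Bayes formula defines this function for every boundary condition $\theta$ and all data $Y$, and
\begin{equation}\label{eq:cov}
m_u(g\theta,g\cdot Y)=\rho(g_u)\,m_u(\theta,Y),\qquad m_u(\theta h,Y)=m_u(\theta,Y)\,\rho(h).
\end{equation}
Hence $A_u:=\rho(\theta_u)^*m_u(\theta,Y)$ depends only on the noise $Z$ on the edges meeting $u+\Lambda_R$. By Schur's lemma, $\E A_u=\E A_u^*A_u=\E m_u^*m_u=q^R(t)I$. For $|u-v|_\infty>2R+2$, independence gives
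\begin{equation}\label{eq:wired}
\E\big\|\rho(\theta_u\theta_v^{-1})-m_um_v^*\big\|^2=\E\|I-A_uA_v^*\|^2=1-q^R(t)^2 .
\end{equation}

\section{Results for grids}\label{sec:results}

Fix levels $t_0<t_1<t$ such that $q_0:=q(t_0)>0$, and let $\Gamma=\rho(G)$. We always denote by $Y^0$ a copy of the data degraded to level $t_0$, and regard it as known to the statistician.

Three lengths $R,L,r_0$ are chosen below. Constants $C,c$ may depend on $d$, $G$, $\rho$, $q_0$ and the levels, but \emph{not} on these lengths or on any accuracy parameter. Constants $C'$ may depend on the lengths and accuracies as well.

\subsection{A finite-size criterion}

The \emph{frame} of a configuration $\sigma$ is the field $m(\sigma)=(m_u(\sigma,Y^0))_u$, defined with radius $R$ and level $t_0$. For a field of matrices $F$, we write
\[
\|F\|_x:=\avg_{u\in B_x}\|F_u\|,\qquad B_x:=x+\Lambda_L .
\]
The following lemma, proved in Appendix~\ref{app:frames}, says that the data determine the true frame on one block, up to an element of $\Gamma$.

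\begin{lemma}\label{lem:frames}
For every $\delta\in(0,1)$ there are integers $1\le R\le\delta^2L$ and $r_0\ge4L$ such that $q^R(t_0)\le q_0+\delta^2$ and the following holds. If $\hat\theta$ is sampled from the posterior given the level $t_1$ observations in $x+\Lambda_{r_0}$, then
\[
\E\min_{h\in\Gamma}\|m(\theta)-m(\hat\theta)h\|_x\le\delta .
\]
\end{lemma}

From now on $R,L,r_0$ are given by this lemma. Let
\[
e_x(\theta):=\Big\|\avg_{u\in B_x}\rho(\theta_u)^*m_u(\theta)-q_0I\Big\| .
\]
The summands have range of dependence $O(R)$, so $\E e_x(\theta)\le C\delta$. For $h,h'\in\Gamma$ we have
\begin{equation}\label{eq:nondeg}
q_0\|h-h'\|\le\|m(\theta)(h-h')\|_x+Ce_x(\theta).
\end{equation}
This allows us to align two estimates of a frame. If $g\in\Gamma$ minimizes $\|F-F'g\|_y$, then for all $h,h'\in\Gamma$,
\begin{equation}\label{eq:align}
\|g-h'h^{-1}\|\le C\big(\|m(\theta)-Fh\|_y+\|m(\theta)-F'h'\|_y+e_y(\theta)\big).
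\end{equation}
Indeed, comparing $g$ with $h'h^{-1}$ shows that $\|m(\theta)(h^{-1}-h'^{-1}g)\|_y$ is at most twice the sum of the first two terms, and \eqref{eq:nondeg} applies.

Lemma~\ref{lem:frames} gives no control on the ratio $r_0/L$. To renormalize we need to synchronize two blocks using a box whose size is comparable to their distance. Define
\[
\err_s(x,y;\Lambda):=\inf\,\E\min_{h\in\Gamma}\big(\|m(\theta)-F^xh\|_x+\|m(\theta)-F^yh\|_y\big),
\]
where the infimum is over estimators $(F^x,F^y)$ based on the level $s$ observations in $\Lambda$ and their degraded copy. If $\sigma$ is a posterior sample, then $m(\sigma)$ attains this infimum up to a factor $2$, because $\theta$ and $\sigma$ are conditionally i.i.d. Aligning two estimators on $B_y$ and using \eqref{eq:align}, we get
\begin{equation}\label{eq:triangle}
\err_s(x,z;\Lambda)\le C\big(\err_s(x,y;\Lambda)+\err_s(y,z;\Lambda)+\delta\big).
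\end{equation}
Let $\Delta_s(\ell,r):=\max_{y\in\Lambda_\ell}\err_s(0,y;\Lambda_r)$.

\begin{mainthm}\label{thm:B}
For every $\beta>0$ and all sufficiently small $\delta$, we have $\Delta_t(\ell,12\ell)\le\beta$ for all large $\ell$.
\end{mainthm}

The proof occupies Sections~\ref{sec:stiff} and~\ref{sec:proof}.

\subsection{The algorithm}

Theorem~\ref{thm:B} produces a synchronization problem whose noise is weak but dependent. The next proposition, proved in Appendix~\ref{app:weak}, solves such problems. Let $\mathbb G$ be the unitary group of the space of $\rho$ if $d\ge3$, and let $\mathbb G=\Gamma$ if $d=2$.

\begin{proposition}\label{prop:weak}
For every $D$ there are $\eps_0>0$, $C_D$ and an odd integer $K\ge3$ with the following property. Let $\psi_x$ and $X_{xy}=X_{yx}^{-1}$ be $\mathbb G$-valued random variables on the vertices and edges of $\Z^d$. Assume that their joint law is invariant under translations and coordinate reflections, has range of dependence at most $D$, and satisfies $\E\|X_{xy}-\psi_x\psi_y^{-1}\|^2\le\eps\le\eps_0$.

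For each $k$, tile $\Z^d$ by cubes $Q$ of side $K^k$. There are $\mathbb G$-valued variables $\psi^{(k)}_Q$, $f^{(k)}_x$ and, for adjacent cubes, $X^{(k)}_{QQ'}$, such that
\[
\avg_{x\in Q}\E\big\|\psi_x-f_x^{(k)}\psi_Q^{(k)}\big\|\le C_D\sqrt\eps,\qquad
\E\big\|X^{(k)}_{QQ'}-\psi_Q^{(k)}(\psi_{Q'}^{(k)})^{-1}\big\|^2\le2^{-k}\eps .
\]
The variables $f^{(k)}$ and $X^{(k)}$ are computed, using independent randomness, from the values of $X$ within distance $CK^k$. The total time is linear in the volume, uniformly in $k$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
(a) For distant $u$ and $v$, the matrix $m_um_v^*$ is the conditional mean of $\rho(\theta_u\theta_v^{-1})$ given $Y$ and all the labels outside $u+\Lambda_R$ and $v+\Lambda_R$. With probability $1-o(1)$, independently of $(\theta,Y)$, no label in these two boxes is revealed. Apply \eqref{eq:wired}, and let $n\to\infty$ and then $R\to\infty$.

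(b) If $q(t-)=0$, output zero. Otherwise choose $t_0<t$ with $q_0$ close to $q(t-)$. Choose $\beta$ small, then $\delta\le\beta$ and $\ell\ge2L$ as in Theorem~\ref{thm:B}.

For each $x\in\ell\Z^d$, draw a sample $\sigma^x$ from the posterior given the data in $x+\Lambda_{12\ell}$, independently given the data. Let $\psi_x\in\Gamma$ minimize $\|m(\theta)-m(\sigma^x)\psi_x\|_x$. The algorithm does not know $\psi_x$. By Theorem~\ref{thm:B} and \eqref{eq:nondeg},
\begin{equation}\label{eq:cell}
\E\|m(\theta)-m(\sigma^x)\psi_x\|_y\le C\beta\qquad\text{for all }y\in x+\Lambda_\ell .
\end{equation}
Orient each edge $(x,y)$ of $\ell\Z^d$ by a fair coin. Let $X_{xy}\in\Gamma$ minimize $\|m(\sigma^y)-m(\sigma^x)X_{xy}\|_y$, and set $X_{yx}=X_{xy}^{-1}$. By \eqref{eq:align}, $\E\|X_{xy}-\psi_x\psi_y^{-1}\|^2\le C\beta$. The range of dependence, in units of $\ell$, is an absolute constant. Hence Proposition~\ref{prop:weak} applies when $\beta$ is small.

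Fix a large $M$, and take the largest $k$ with $K^k\ell\le n/M$. Keep the cubes $Q$ of stage $k$ for which all the required data lie in $\Lambda_n$. They cover all but a fraction $O(1/M)$ of $\Lambda_n$, and their number is bounded as $n\to\infty$. Fix one of them, $Q_0$, and let $V_Q$ be the product of the $X^{(k)}$ along a shortest path from $Q$ to $Q_0$. Since $k\to\infty$, we have $\E\|\psi_Q^{(k)}-V_Q\psi_{Q_0}^{(k)}\|\to0$.

If the point $x\in\ell\Z^d$ nearest to $u$ lies in a kept cube $Q$, output
\[
\widehat m_u:=m_u(\sigma^x)\,f_x^{(k)}\,V_Q .
\]
Otherwise output zero. By \eqref{eq:cell} and Proposition~\ref{prop:weak},
\[
\avg_{u\in\Lambda_n}\E\big\|m_u(\theta)-\widehat m_u\psi_{Q_0}^{(k)}\big\|\le C\big(\sqrt\beta+1/M\big)+o(1).
\]
The unitary $\psi_{Q_0}^{(k)}$ cancels in $\widehat m_u\widehat m_v^*$. The claim now follows from \eqref{eq:wired} at level $t_0$.
\end{proof}

The next corollary covers, in particular, the loss for $f(\theta_u)f(\theta_v)$ used in \cite{EM19}.

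\begin{corollary}\label{cor:general}
For all $t$ outside a countable set, and every $f\in L^2(G\times G)$, the Bayes risk for estimating $(f(\theta_u,\theta_v))_{u,v\in\Lambda_n}$ under average square loss is approached arbitrarily closely in time $O(|\Lambda_n|^2)$.
\end{corollary}

\begin{proof}
By right invariance, $f(\theta_u,\theta_v)$ has the same posterior mean as $\bar f(\theta_u\theta_v^{-1})$, where $\bar f(g)=\int f(gh,h)\,{\rm d}h$. Approximate $\bar f$ in $L^2$ by a finite combination of matrix coefficients. The excess risk of an estimator is its squared $L^2$ distance to the posterior mean, so the estimators of Theorem~\ref{thm:A} can be combined linearly. There are only countably many $\rho$.
\end{proof}

\begin{mainthm}\label{thm:C}
Given all the observations on $\Z^d$, let $\chi_{uv}=\E\|\E[\rho(\theta_u\theta_v^{-1})\mid Y]\|^2$. Then
\[
q(t-)^2\le\liminf_{|u-v|\to\infty}\chi_{uv}\le\limsup_{|u-v|\to\infty}\chi_{uv}\le q(t)^2 .
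\]
Consequently $t_c:=\inf\{t:q(t)>0\}$ is the threshold for recovery of distant pairs on $\Z^d$, for nontrivial Bayes risk in $\Lambda_n$, and for nontrivial risk in linear time. For $G=\Z_2$ with outlier noise, the two thresholds $\tilde\delta_c$ and $\delta_c$ of \cite{El21} both equal $t_c$, for all $d\ge2$.
\end{mainthm}

The proof, together with the definitions of $\tilde\delta_c$ and $\delta_c$, is in Appendix~\ref{app:thresholds}.

\section{Stiffness of the ordered phase}\label{sec:stiff}

In this section and the next we work in a box $\Lambda_r$ with $r\ge2r_0$ and edge set $E$, at two levels $t_1\le s_-<s\le t$.

\subsection{Twists, costs and phases}

For a random field $Z=(Z_e)_{e\in E}$ with an arbitrary law $\mu$, we measure its distance from true noise of level $s$ by
\[
\sd_s(Z):=\begin{cases}W_2^2(\mu,P_s^{\otimes E})&\text{for Gaussian noise,}\\ D(\mu\,\|\,P_s^{\otimes E})&\text{for outlier noise.}\end{cases}
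\]
Here $W_2$ is the Euclidean Wasserstein distance and $D$ is relative entropy. Neither is normalized by the volume. The properties we need are collected in the following lemma, proved in Appendix~\ref{app:noise}.

\begin{lemma}\label{lem:noise}
Let $s'<s$ and $T=T_{s\to s'}$. Let $S$ be a discrete variable defined jointly with $Z$.
\begin{enumerate}
\item[(a)] The conditional laws of $Z$ satisfy $\E\,\sd_s(Z\mid S)\le C(\sd_s(Z)+H(S))$.
\item[(b)] $\sd_{s'}(TZ)\le\sd_s(Z)$, and $H(S)\le C\big(H(S\mid TZ)+\sd_s(Z)\big)$.
\item[(c)] There are an auxiliary variable $U$ and probability measures $M_e=M_e(Z,U)$ with
\[
\sum_{e\in E}\E\,D\big(M_e\,\|\,T(Z_e)\big)\le C\sd_s(Z),
\]
such that a field $Z^\downarrow$ drawn from $\bigotimes_eM_e$ has law exactly $P_{s'}^{\otimes E}$.
\end{enumerate}
\end{lemma}

We call $Z^\downarrow$ a \emph{repair} of $Z$. We always generate it independently of all other variables, given $Z$.

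Call a probability measure $w$ on $\Lambda_{r/2}$ \emph{$N$-spread} if $w(x)\le1/N$ for all $x$. We write $\E_w$ for an expectation that includes an independent point $x\sim w$. Condition on $(Z,U)$, and let $\mathrm{TV}_x$ be the total variation distance between the laws of $TZ$ and $Z^\downarrow$ restricted to $x+\Lambda_{r_0}$. Each edge lies in at most $|\Lambda_{r_0}|$ of these boxes. So, by the inequalities of Pinsker and Jensen,
\begin{equation}\label{eq:TV}
\E_w\mathrm{TV}_x\le C'\sqrt{\sd_s(Z)/N}\qquad\text{if $w$ is $N$-spread.}
\end{equation}

\begin{definition}
A \emph{twist} is a random pair $(\tau,Z)$, where $\tau\in G^{\Lambda_r}$ and $Z$ is a field on $E$. Its \emph{cost} is $\sd_s(Z)+\sd_s(\tau\cdot Z)$.
\end{definition}

A twist describes two explanations of the same data. Given any $\theta$, put $\sigma=\theta\tau^{-1}$. Then $Y=\theta\cdot Z=\sigma\cdot(\tau\cdot Z)$. The basic example takes for $\theta$ the truth and for $\sigma$ a posterior sample. This twist has cost zero, since $(\sigma,Y)$ and $(\theta,Y)$ have the same law.

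With $Y^0=T_{s\to t_0}Y$, we define the \emph{phase} at $x\in\Lambda_{r/2}$ by
\[
\varphi_x(\tau,Z):=\E^\circ\Phi_x,\qquad \Phi_x:=q_0^{-1}\avg_{u\in B_x}m_u(\sigma,Y^0)^*\rho(\theta_u).
\]
Here $\E^\circ$ is the expectation with $\theta,\sigma,Y$ held fixed. By \eqref{eq:cov}, $\varphi_x$ does not depend on the choice of $\theta$, and $\varphi_x(g\tau,Z)=\rho(g)\varphi_x(\tau,Z)$ for a constant $g\in G$. Clearly $\|\varphi_x\|\le1/q_0$. Moreover,
\begin{equation}\label{eq:smooth}
\E^\circ\|\Phi_x-\varphi_x\|\le C\delta,\qquad\text{and}\qquad\|\varphi_x-\varphi_y\|\le C\delta\ \text{ if $x,y$ are neighbors.}
\end{equation}
The first bound holds because the summands have range of dependence $O(R)$ under $\E^\circ$. The second holds because $B_x$ and $B_y$ differ in a fraction $O(1/L)$ of their sites.

The next lemma says that, where the noise looks typical, the phase behaves like a homomorphism to $\Gamma$.

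\begin{lemma}\label{lem:phase}
There are functions $b_x(Z)\ge0$ such that, for all $\tau,\tau',Z$,
\begin{align}
\dist(\varphi_x(\tau,Z),\Gamma)+\E^\circ\|m(\theta)-m(\sigma)\varphi_x(\tau,Z)\|_x&\le b_x(Z)+b_x(\tau\cdot Z),\label{eq:group}\\
\|\varphi_x(\tau'\tau,Z)-\varphi_x(\tau',\tau\cdot Z)\,\varphi_x(\tau,Z)\|&\le b_x(Z)+b_x(\tau\cdot Z)+b_x(\tau'\tau\cdot Z).\label{eq:hom}
\end{align}
Furthermore, for every random $Z$ and every $N$-spread $w$,
\begin{equation}\label{eq:typical}
\E_wb_x(Z)\le C\delta+C'\sqrt{\sd_s(Z)/N}.
\end{equation}
\end{lemma}

\begin{proof}
Degrade $Y=\theta\cdot Z$ to level $t_1$. From the result generate $Y^0$ and the sample $\hat\theta$ of Lemma~\ref{lem:frames}. Let $h_\theta$ minimize $\|m(\theta)-m(\hat\theta)h\|_x$ over $h\in\Gamma$, and let $\zeta(\theta)$ be this minimum plus $e_x(\theta)$. Set $b_x(Z)=C(\delta+\E^\circ\zeta(\theta))$. By gauge symmetry this depends only on $Z$. For true noise, $\E\zeta(\theta)\le C\delta$. Since $\zeta$ is bounded and involves only the edges in $x+\Lambda_{r_0}$, \eqref{eq:typical} follows from \eqref{eq:TV}.

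The same $Y^0$ and $\hat\theta$ serve for every explanation of $Y$. With $h=h_\sigma^{-1}h_\theta$, we have $\|m(\theta)-m(\sigma)h\|_x\le\zeta(\theta)+\zeta(\sigma)$. Replacing $m_u(\sigma)^*$ by $h\,m_u(\theta)^*$ in $\Phi_x$ gives $\|\Phi_x-h\|\le C(\zeta(\theta)+\zeta(\sigma))$. By \eqref{eq:smooth},
\[
\E^\circ\|\varphi_x-h_\sigma^{-1}h_\theta\|\le C\big(\delta+\E^\circ\zeta(\theta)+\E^\circ\zeta(\sigma)\big).
\]
This implies \eqref{eq:group}. For \eqref{eq:hom}, apply it to the three pairs among $\theta$, $\sigma$ and $\sigma'=\sigma\tau'^{-1}$, and use $(h_{\sigma'}^{-1}h_\sigma)(h_\sigma^{-1}h_\theta)=h_{\sigma'}^{-1}h_\theta$.
\end{proof}

\subsection{The stiffness bound and the proof of Theorem~\ref{thm:B}}

In the analysis we allow a limited amount of side information, and then reduce this amount step by step.

\begin{definition}
Consider the model $(\theta,Y)$ of level $s_-$ on $\Lambda_r$. The box is \emph{$(s_-,J,\eps)$-anchored} if there is a random variable $\Xi$ such that:
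\begin{enumerate}
\item[(i)] its conditional law given $(\theta,Y,Y^0)$ always has relative entropy at most $J$ with respect to some fixed law;
\item[(ii)] for every $x\in\Lambda_{r/2}$, some estimator $F^x=F^x(Y,Y^0,\Xi)$ satisfies $\E\|m(\theta)-F^x\|_x\le\eps$.
\end{enumerate}
\end{definition}

A \emph{family} is a nonempty set $\cP$ of edge-disjoint lattice segments $[x,y]\subset\Lambda_{r/2}$ of positive length, all parallel to one coordinate axis. A twist is \emph{$\beta$-strong} on $\cP$ if
\[
\avg_{[x,y]\in\cP}\E\|\varphi_x-\varphi_y\|\ge\beta .
\]
Let $\gamma=5/2$ if $d\ge3$, and $\gamma=3/2$ if $d=2$. What matters is that $\gamma<d$.

\begin{proposition}\label{prop:stiff}
For every $\beta>0$ there is $\eps>0$ such that, for every $\delta\le\eps$, there is $\kappa>0$ with the following property for all $r\ge2r_0$. Suppose that $\Lambda_r$ is $(s_-,J,\eps)$-anchored, with $J\ge1$. If a twist of cost $\cost$ is $\beta$-strong on a family of $N$ segments of length at most $\ell$, then
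\[
\cost+J\ge\kappa N\ell^{1-\gamma}.
\]
\end{proposition}

When the segments fill the box, the bound is of order $r^d\ell^{-\gamma}$. This should be compared with the energy $r^d\ell^{-2}$ of a spin wave, or $r^d\ell^{-1}$ of a stack of domain walls. The proposition is proved in Section~\ref{sec:proof}.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Say that $\mathbf A(s,\alpha)$ holds if, for every $\eps>0$ and all sufficiently small $\delta$, there is $C'$ such that $\Lambda_r$ is $(s,C'r^{d-\alpha},\eps)$-anchored for all large $r$.

\emph{Step 1: $\mathbf A(t_1,1)$ holds.} For each edge $(u,v)$ leaving $\Lambda_r$, let $\Xi$ contain $\theta_uZ'_{uv}$, with fresh noise $Z'_{uv}\sim P_{t_0}$. Then $J\le Cr^{d-1}$. Conditioning on $(Y^0,\Xi)$ is equivalent to revealing the labels outside $\Lambda_r$ in the model of level $t_0$. Thus $F_u=\E[\rho(\theta_u)\mid Y^0,\Xi]$ satisfies $\E\|F_u\|^2\ge q_0$. If $u+\Lambda_{R+1}\subset\Lambda_r$, it is a conditional expectation of $m_u(\theta)$. Hence $\E\|m_u(\theta)-F_u\|^2\le q^R(t_0)-q_0\le\delta^2$.

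\emph{Step 2: from anchoring to synchronization.} Assume $\mathbf A(s_-,\alpha)$. Let $s>s_-$, let $a\in(0,1]$ satisfy $a\gamma<\alpha$, and put $\ell=\lfloor r^a/4\rfloor$. We claim that for every $\beta>0$, all small $\delta$ and all large $r$,
\begin{equation}\label{eq:sync}
\Delta_s(\ell,3r)\le C\beta .
\end{equation}
Fix an axis and a length $1\le\ell'\le\ell$. There is a family of $N\ge cr^d/\ell$ segments with this direction and length. For large $r$ we have $\kappa N\ell^{1-\gamma}\ge c\kappa r^{d-a\gamma}>C'r^{d-\alpha}$. The twist between the truth $\theta$ and a posterior sample $\sigma$ has cost zero. By Proposition~\ref{prop:stiff}, some segment therefore satisfies $\E\|\varphi_x-\varphi_y\|<\beta$.

By \eqref{eq:group} and \eqref{eq:typical}, the estimator $m(\sigma)$ shows that $\err_s(x,y;\Lambda_r)\le C\beta$. By translation invariance, $\err_s(x',y';x'+\Lambda_{2r})\le C\beta$ for every translate $[x',y']$ of this segment, whichever endpoint is called $x'$. Any point of $\Lambda_\ell$ is joined to $0$ by at most $d$ axis-parallel segments inside $\Lambda_\ell$, each of length at most $\ell$. Now \eqref{eq:triangle} gives \eqref{eq:sync}.

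\emph{Step 3: from synchronization to anchoring.} If $a<1$, then \eqref{eq:sync} implies $\mathbf A(s,ad)$. To anchor $\Lambda_{r'}$, put $r=\lfloor r'/6\rfloor$. Let $\Xi$ list the values of $m(\theta)$ on the blocks $B_y$, $y\in\ell\Z^d\cap\Lambda_{r'/2}$, rounded to precision $\delta$. It takes at most $\exp(C'r^{d-ad})$ values, which gives (i). Given $x\in\Lambda_{r'/2}$, choose such a $y$ within distance $\ell$ of $x$. Estimate the frames on $B_x$ and $B_y$ jointly from the data in $x+\Lambda_{3r}$, and align the estimate with $\Xi$ on $B_y$. By \eqref{eq:align}, the resulting estimator has error at most $C(\beta+\delta)$ on $B_x$, which gives (ii).

\emph{Step 4: iteration.} Let $a_1=1/3$ and $a_{i+1}=\min(1,7a_i/6)$. Then $a_1\gamma<1$ and $a_{i+1}\gamma<a_id$, and $a_9=1$. Alternate Steps 2 and 3 along nine increasing levels in $(t_1,t]$, the last being $t$. The final application of Step 2, with $r=4\ell$, is the theorem.
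\end{proof}

\section{Proof of Proposition~\ref{prop:stiff}}\label{sec:proof}

Assume that $\Lambda_r$ is $(s_-,J,\eps)$-anchored, with $J\ge1$ and $\delta\le\eps\le1/2$. We perform two operations on a twist. Conditioning makes its phases nearly deterministic, and composition amplifies their differences. Together they shorten the segments while keeping the twist strong. By \eqref{eq:smooth}, this cannot continue down to length one.

\subsection{Conditioning}

The next lemma is the heart of the proof. Its error tends to zero with $\eps$, while the cost grows by a factor that does not depend on $\eps$.

\begin{lemma}\label{lem:pin}
There is $\kappa_0=\kappa_0(\eps,r_0)>0$ with the following property. Let $w$ be $N$-spread, and let $(\tau,Z)$ be a twist of cost $\cost\le\kappa_0N$. Then there are a random variable $\cS$ and $\cS$-measurable elements $\bphi_x\in\Gamma$ such that
\[
\E\big[\text{cost of the conditional law of $(\tau,Z)$ given }\cS\big]\le C(\cost+J),\qquad
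\E_w\|\varphi_x-\bphi_x\|\le C\eps^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $k=\lceil(\cost+J)\eps^{-1/2}\rceil$. Draw $x_1,\dots,x_k$ independently from $w$. For each $i$, draw an independent uniform translate of the cubic grid of mesh $\eps^{1/4}$ in the space of matrices. Let $\cA_i$ consist of $x_i$ and this grid, and let $S_i$ be the cell containing $\varphi_{x_i}$. At most $C\eps^{-C}$ cells can occur. Write $S=(S_i)_{i\le k}$ and $\cA=(\cA_i)_{i\le k}$. All entropies below are conditional on $\cA$. We claim that
\begin{equation}\label{eq:entropy}
H(S)\le C(\cost+J).
\end{equation}

Fix $s_1\in(s_-,s)$ and put $Z_1=T_{s\to s_1}Z$. Let $\theta$ be an independent Haar field, and set $\sigma=\theta\tau^{-1}$ and $Y_1=\theta\cdot Z_1$. By Lemma~\ref{lem:noise}(b),
\begin{equation}\label{eq:H1}
H(S)\le C\big(H(S\mid\theta,Y_1)+\cost\big).
\end{equation}
The field $\tau\cdot Z_1$ is a degraded copy of $\tau\cdot Z$, so $\sd_{s_1}(\tau\cdot Z_1)\le\cost$. Let $Z^\downarrow$ be its repair to level $s_-$, and put $Y^\downarrow=\sigma\cdot Z^\downarrow$.

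Because $\theta$ is Haar and independent of $(\tau,Z^\downarrow)$, so is $\sigma$. Therefore $(\sigma,Y^\downarrow)$ is an exact sample of the model of level $s_-$, with $\sigma$ as the truth. Generate the corresponding $Y^0$, $\Xi$ and $F^x$ from this sample, and define
\[
\widehat\varphi_x:=q_0^{-1}\avg_{u\in B_x}(F^x_u)^*\rho(\theta_u).
\]
By anchoring, $\E\|\widehat\varphi_x-\Phi_x\|\le C\eps$, where $\Phi_x$ is computed from this $Y^0$. If $Y^\downarrow$ had been obtained from $Y_1$ by plain degradation, then \eqref{eq:smooth} would give $\E\|\Phi_x-\varphi_x\|\le C\eps$. The effect of the repair is bounded by \eqref{eq:TV}. For small $\kappa_0$ we conclude that
\[
\E_w\|\widehat\varphi_x-\varphi_x\|\le C\eps+C'\sqrt{\cost/N}\le C\eps .
\]
Thus $\widehat\varphi_{x_i}$ falls outside the cell $S_i$ with probability at most $C\eps^{3/4}$. By Fano's inequality,
\begin{equation}\label{eq:H2}
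H(S\mid\theta,Y^\downarrow,Y^0,\Xi)\le Ck\eps^{1/2}\le C(\cost+J).
\end{equation}

It remains to bound the information contained in the extra variables. Comparing the conditional law of $Y^\downarrow$ with $T_{s_1\to s_-}(Y_1)$, Lemma~\ref{lem:noise}(c) gives $I(S;Y^\downarrow\mid\theta,Y_1)\le C\cost$. Given $Y^\downarrow$, the field $Y^0$ carries no further information. By the definition of anchoring, $I(S;\Xi\mid\theta,Y_1,Y^\downarrow,Y^0)\le J$. Together with \eqref{eq:H1}, \eqref{eq:H2} and the chain rule, these bounds prove \eqref{eq:entropy}.

Let $\cS=(\cA_i,S_i)_{i<k}$. The bound on the cost follows from \eqref{eq:entropy} and Lemma~\ref{lem:noise}(a), applied to $Z$ and to $\tau\cdot Z$. By exchangeability, $H(S_i\mid S_{<i})$ is nonincreasing in $i$. Hence
\[
H(S_k\mid S_{<k})\le H(S)/k\le C\eps^{1/2}.
\]
Two independent samples from a law of entropy $H$ coincide with probability at least $1-H$. So for two copies of the twist that are independent given $\cS$, the phases at $x_k$ lie in the same cell with probability at least $1-C\eps^{1/2}$. It follows that $\E_w\|\varphi_x-\E[\varphi_x\mid\cS]\|\le C\eps^{1/4}$.

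Let $\bphi_x$ be a point of $\Gamma$ nearest to $\E[\varphi_x\mid\cS]$. By \eqref{eq:group} and \eqref{eq:typical}, $\E_w\dist(\varphi_x,\Gamma)\le C\eps$, and the second bound follows.
\end{proof}

\subsection{Composition}

When $\Gamma$ is infinite, a phase difference along a segment may split into many small differences. We enlarge them by taking powers. In a non-abelian group $h^j$ and $h'^j$ can stay close for all $j$, for instance when $h'$ is a nearby conjugate of $h$. A random shift removes this obstruction.

\begin{lemma}\label{lem:power}
There is $c_*>0$, depending only on $\Gamma$, with the following property. For each $a\in(0,2]$ there is an integer $1\le j\le C/a$ such that, for $g$ Haar distributed on $\Gamma$ and all $h,h'\in\Gamma$,
\[
a\le\|h-h'\|\le2a\quad\Longrightarrow\quad\E\|(gh)^j-(gh')^j\|\ge c_* .
\]
If $\Gamma$ is finite we can take $j=1$.
\end{lemma}

\begin{proof}
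If $\Gamma$ is finite, or $a$ is bounded below, take $j=1$. Otherwise $\Gamma$ is a compact Lie group of positive dimension, and $h'=h\exp X$ with $X$ in its Lie algebra and $\|X\|\asymp a$. The element $v=gh$ is Haar distributed. For $ja\le1$,
\[
(gh')^j(gh)^{-j}=\prod_{i=1}^j\exp({\rm Ad}_v^iX)=I+\sum_{i=1}^j{\rm Ad}_v^iX+O(j^2a^2).
\]
Let $\Pi_v$ be the orthogonal projection onto the fixed space of ${\rm Ad}_v$. The sum has norm at least $j\|\Pi_vX\|$.

The quadratic form $X\mapsto\E\|\Pi_vX\|^2$ is Ad-invariant, so its kernel is an ideal. Every $v$ in the identity component lies in a maximal torus. The Lie algebra of this torus is fixed by ${\rm Ad}_v$ and meets every nonzero ideal nontrivially. Hence the kernel is zero, and $\E\|\Pi_vX\|\ge c\|X\|$. The expectation in the statement is thus at least $cja-Cj^2a^2$. Take $j=\lfloor c_1/a\rfloor$ for a small constant $c_1$.
\end{proof}

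\begin{lemma}\label{lem:compose}
Assume Gaussian noise. Let $w$ be $N$-spread, and let a twist of cost $\cost$ satisfy $\E_w\|\varphi_x-\bphi_x\|\le\eta$ for deterministic $\bphi_x\in\Gamma$. For all $g\in\Gamma$ and $j\ge1$, there is a twist of cost at most $2j^2\cost$ whose phases $\varphi'_x$ satisfy
\[
\E_w\|\varphi'_x-(g\bphi_x)^j\|\le Cj(\eta+\eps)+C'j^2\sqrt{\cost/N}.
\]
\end{lemma}

\begin{proof}
Multiplying $\tau$ on the left by a constant preserves the cost and multiplies all the phases by the image of that constant. So we may assume that $g=I$.

Couple $Z$ and $\tau\cdot Z$ optimally to fields $X$ and $X'$ of law $P_s^{\otimes E}$. Since $X$ and $X'$ have the same law, we can glue $j$ copies into a chain in which each $(\tau_i,Z_i,X_{i-1},X_i)$ is distributed as $(\tau,Z,X,X')$. Put $Z^{(0)}=X_0$ and $Z^{(i)}=\tau_i\cdot Z^{(i-1)}$. Gauge transformations are Euclidean isometries. By induction, both $Z^{(i)}-X_i$ and $Z^{(i-1)}-Z_i$ have $L^2$ norm at most $i\sqrt{2\cost}$. In particular $\sd_s(Z^{(i)})\le2j^2\cost$ for all $i\le j$. The new twist is $(\tau_j\cdots\tau_1,X_0)$, and its cost is as claimed.

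Write $\varphi^{(i)}_x=\varphi_x(\tau_i\cdots\tau_1,X_0)$. By \eqref{eq:hom} and \eqref{eq:typical}, for $i\ge2$,
\[
\E_w\big\|\varphi_x^{(i)}-\varphi_x(\tau_i,Z^{(i-1)})\,\varphi_x^{(i-1)}\big\|\le C\eps+C'j\sqrt{\cost/N}.
\]
The map $Z\mapsto\varphi_x(\tau,Z)$ is a Gaussian smoothing of a bounded function of the edges in $x+\Lambda_{r_0}$. It is therefore Lipschitz in these coordinates, uniformly in $\tau$. Comparing $Z^{(i-1)}$ with $Z_i$, we get for $i\ge1$
\[
\E_w\big\|\varphi_x(\tau_i,Z^{(i-1)})-\bphi_x\big\|\le\eta+C'j\sqrt{\cost/N}.
\]
Since $\bphi_x$ is unitary and $\|\varphi_x^{(i-1)}\|\le1/q_0$, the error $\E_w\|\varphi^{(i)}_x-\bphi_x^{\,i}\|$ increases by at most $C(\eta+\eps)+C'j\sqrt{\cost/N}$ at each step.
\end{proof}

\subsection{Descent to the lattice scale}

We may assume that $\beta\le c_*/2$. Below, $C_\beta$ and $c_\beta$ are like $C$ and $c$, but may also depend on $\beta$.

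\begin{lemma}\label{lem:descent}
Let $K\ge2$ be an integer. Let $\eps$ be small enough in terms of $K$ and $\beta$, and then let $\kappa_1$ be small enough in terms of $K,\beta,\eps,r_0$. Suppose that a twist of cost $\cost$ is $\beta$-strong on a family of $N$ segments of length at most $\ell$, and that $\cost+J\le\kappa_1N$. Then some twist of cost $\cost'$ is $\beta$-strong on a family of $N'$ segments of length at most $\lceil\ell/K\rceil$, where
\[
\frac{\cost'+J}{N'}\le C_\beta K\log K\cdot\frac{\cost+J}N .
\]
If $\Gamma$ is finite, the factor $C_\beta K\log K$ can be replaced by $C_\beta\log K$.
\end{lemma}

\begin{proof}
Cut each segment into at most $K$ pieces of length at most $\lceil\ell/K\rceil$. Let $\cQ$ be the resulting family, so that $N\le|\cQ|\le KN$. Let $w$ be the law of a uniform endpoint of a uniform element of $\cQ$. Each site is an endpoint at most twice, so $w$ is $N$-spread.

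Apply Lemma~\ref{lem:pin}. The phases are bounded, so with probability at least $c_\beta$ the conditional twist given $\cS$ is $\beta/2$-strong on the original family. By Markov's inequality, we can fix a value of $\cS$ for which, in addition, the conditional twist has cost $\cost_1\le C_\beta(\cost+J)$ and error $\eta:=\E_w\|\varphi_x-\bphi_x\|\le C_\beta\eps^{1/4}$. The field $\bphi$ is now deterministic. By the triangle inequality, for small $\eps$,
\[
\sum_{[x,y]\in\cQ}\|\bphi_x-\bphi_y\|\ge\frac{\beta N}2-2KN\eta\ge\frac{\beta N}4 .
\]
The terms smaller than $\beta/(8K)$ contribute at most $\beta N/8$. The others fall into at most $C_\beta\log K$ dyadic ranges. Hence there is $a\in[\beta/(8K),2]$ such that the family $\cP'$ of segments with $a\le\|\bphi_x-\bphi_y\|\le2a$ has size
\[
N'\ge\frac{c_\beta N}{a\log K}.
\]

Take $j\le C/a\le C_\beta K$ from Lemma~\ref{lem:power}. By averaging, some $g\in\Gamma$ satisfies
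\[
\avg_{[x,y]\in\cP'}\|(g\bphi_x)^j-(g\bphi_y)^j\|\ge c_* .
\]
If $j=1$, take $g=I$ and keep the conditional twist. This covers outlier noise. If $j>1$, apply Lemma~\ref{lem:compose} to the conditional twist. In both cases, replacing $(g\bphi_x)^j$ by the new phases changes the last average by at most
\[
\frac{2|\cQ|}{N'}\,\E_w\|\varphi_x'-(g\bphi_x)^j\|\le C_\beta K\log K\,\big(K\eps^{1/4}+C'K^2\sqrt{\kappa_1}\big)\le\frac{c_*}2 .
\]
The new twist is therefore $\beta$-strong on $\cP'$. Its cost satisfies $\cost'\le2j^2\cost_1$, so
\[
\frac{\cost'+J}{N'}\le C_\beta\,j^2a\log K\cdot\frac{\cost+J}N .
\]
Finally $j^2a\le C/a\le C_\beta K$, and $j^2a\le2$ if $\Gamma$ is finite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stiff}]
The constant $C_\beta$ does not depend on $K$, $\eps$ or $\delta$. So we can first choose $K$ such that the factor in Lemma~\ref{lem:descent} is at most $K^{\gamma-1}$. (Recall that $\Gamma$ is finite when $d=2$.) Next choose $\eps$ as in that lemma, and so small that $C\eps<\beta$ for the constant in \eqref{eq:smooth}. Given $\delta\le\eps$, choose $\kappa_1$ and set $\kappa=\kappa_1K^{1-\gamma}$.

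Suppose that $(\cost+J)/N<\kappa\ell^{1-\gamma}$, and let $k=\lceil\log_K\ell\rceil$. Since $K^k\le K\ell$, the ratio stays below $\kappa_1$ during $k$ applications of Lemma~\ref{lem:descent}. We end with a twist that is $\beta$-strong on segments of length one. This contradicts \eqref{eq:smooth}.
\end{proof}

\appendix

\section{Information inequalities: Technical proofs}

\subsection{Proof of Lemma~\ref{lem:frames}}\label{app:frames}

Let $\eta=\delta/14$. Choose $R\ge1$ with $q^R(t_0)\le q_0+\eta^2$, and then $L\ge R/\delta^2$.

For small $\lambda>0$, an observation of level $t_1$ can be split, using independent randomness, into conditionally independent observations $Y^0_e$ and $\widetilde Y_e$ of levels $t_0$ and $\lambda$. For Gaussian noise, degrade to level $t_0+\lambda$ and rotate the result together with a fresh Gaussian matrix. For outlier noise, let $p(\cdot\mid g)$ be the required law of the pair when $\theta_u\theta_v^{-1}=g$. Given the observation $y$, draw the pair from
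\[
t_1^{-1}\Big[p(\cdot\mid y)-(1-t_1)\avg_{g\in G}p(\cdot\mid g)\Big].
\]
This gives the required law. It is strictly positive at $\lambda=0$, hence also for small $\lambda$. In both models the first component is produced by $T_{t_1\to t_0}$.

Let $\bar m_u=\E[\rho(\theta_u)\mid Y^0,\widetilde Y,\theta_{\Z^d\setminus(u+\Lambda_R)}]$. Only finitely many edges matter, so we can fix $\lambda>0$ with $\E\|\bar m_u\|^2\le q_0+2\eta^2$.

Take $r$ large. Let $\mathcal W$ consist of the labels outside $\Lambda_r$ and of $(Y^0,\widetilde Y)$ on the edges not contained in $\Lambda_r$. Pack at least $c(r/L)^d$ disjoint boxes $x_i+\Lambda_{3L}$ into $\Lambda_r$, and let $\widetilde Y^{(i)}$ be the restriction of $\widetilde Y$ to the $i$-th box. Let $\mathcal D_i$ consist of $Y^0$ on $\Lambda_r$ and of $\widetilde Y^{(1)},\dots,\widetilde Y^{(i-1)}$. By the chain rule and data processing,
\[
\sum_iI\big(\widetilde Y^{(i)};\mathcal W\mid\mathcal D_i\big)\le I(\theta_{\Lambda_r};\mathcal W)\le Cr^{d-1}.
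\]
So some term is at most $CL^d/r$. Fix such an $i$.

Let $\omega=(\theta_u\theta_v^{-1})$, where $(u,v)$ ranges over the edges of the $i$-th box. Let $\mu^+$ and $\mu$ be the conditional laws of $\omega$ given $(\mathcal D_i,\mathcal W)$ and given $\mathcal D_i$. By Pinsker's inequality, their images under the channel $\omega\mapsto\widetilde Y^{(i)}$ are at total variation distance $o(1)$ in probability as $r\to\infty$. This channel is continuous and injective on probability measures, since it is a Gaussian convolution or an invertible matrix. By compactness, $W_1(\mu^+,\mu)\to0$ in probability.

Let $m^+_u=\E[\rho(\theta_u)\mid\mathcal D_i,\mathcal W]$. For $u\in B_{x_i}$, both $m_u^+$ and $m_u(\theta)$ are conditional expectations of $\bar m_u$ with second moment at least $q_0$. Hence $\E\|m_u^+-m_u(\theta)\|\le3\eta$.

By \eqref{eq:cov}, for fixed $Y^0$ and $m^+$, the quantity $f=\min_{h\in\Gamma}\|m(\theta)h-m^+\|_{x_i}$ is a function of $\omega$. It is bounded, and Lipschitz with a constant depending only on $Y^0$ in the $i$-th box. Therefore
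\[
\E\int f\,{\rm d}\mu\le\E\int f\,{\rm d}\mu^++o(1)\le3\eta+o(1).
\]
For large $r$, a sample $\theta'$ from the posterior given $\mathcal D_i$ thus satisfies $\E\min_h\|m(\theta)-m(\theta')h\|_{x_i}\le7\eta$. This estimator uses only $Y^0$ and the level $t_1$ data in $x_i+\Lambda_{2r}$. A sample from the posterior given those data has at most twice this error. Take $r_0=2r$ and use translation invariance. \qed

\subsection{Proof of Lemma~\ref{lem:noise}}\label{app:noise}

\noindent{\bf Gaussian noise.} We use three standard facts, all independent of the dimension.
\begin{itemize}
\item Talagrand's inequality $W_2^2(\mu,P_s^{\otimes E})\le2D(\mu\|P_s^{\otimes E})$ \cite{Tal96}.
\item The contraction $D(\mu T_{s\to s'}\|P_{s'}^{\otimes E})\le(s'/s)D(\mu\|P_s^{\otimes E})$, which follows from the logarithmic Sobolev inequality \cite{Gro75}.
\item The capacity bound $I(V;V+bW)\le\E|V|^2/b^2$, for standard Gaussian noise $W$ independent of $V$.
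\end{itemize}
Let $U\sim P_s^{\otimes E}$ be optimally coupled to $Z$, so that $\E|Z-U|^2=\sd_s(Z)$.

(a) By the triangle inequality and the first fact, $\E\,\sd_s(Z\mid S)\le2\E|Z-U|^2+4I(S;U)$, and $I(S;U)\le H(S)$.

(b) Degrading $Z$ and $U$ with the same noise gives the first bound. For the second, fix $s''\in(s',s)$ and let $U''=T_{s\to s''}U$. The second fact gives $I(S;U'')\le(s''/s)H(S)$. We can write
\[
TZ=\sqrt{s'/s''}\,U''+\sqrt{s'/s}\,(Z-U)+\sqrt{1-s'/s''}\,W
\]
with $W$ independent of everything else. The third fact gives $I(S;TZ\mid U'')\le C\sd_s(Z)$. So $I(S;TZ)\le(s''/s)H(S)+C\sd_s(Z)$. Substitute this in $H(S)=I(S;TZ)+H(S\mid TZ)$.

(c) Take $M_e=T(U_e)$. Then $D(M_e\|T(Z_e))=C|Z_e-U_e|^2$.

\medskip
\noindent{\bf Outlier noise.} (a) We have $\E\,\sd_s(Z\mid S)=\sd_s(Z)+I(S;Z)$.

(b) We use Shearer's inequality for relative entropy \cite{MT10}: if $P$ is a product measure and a random set $A$ contains each coordinate with probability $p$, then $\E D(\mu_A\|P_A)\le pD(\mu\|P)$. With data processing, it gives $\sd_{s'}(TZ)\le(s'/s)\sd_s(Z)$. Applying this conditionally on $S$,
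\[
I(S;TZ)\le\E\,\sd_{s'}(TZ\mid S)\le(s'/s)\big(H(S)+\sd_s(Z)\big),
\]
and we conclude as before.

(c) No auxiliary variable is needed. Order the edges, and let $\nu_e$ be the conditional law of $Z_e$ given the earlier coordinates. Consider the signed measure $\alpha_e=(P_s-\nu_e)T$, which has total mass zero. All entries of $T$ are at least $p_0=(1-s'/s)/|G|$. Put
\[
M_e=T(Z_e)+\alpha_e\ \text{ if }\|\alpha_e\|_\infty\le p_0,\qquad M_e=P_{s'}\ \text{ otherwise.}
\]
In both cases $M_e$ averages to $P_{s'}$ when $Z_e\sim\nu_e$. So $Z_e^\downarrow$ has law $P_{s'}$ conditionally on the earlier coordinates of $Z$ and $Z^\downarrow$. In both cases,
\[
D(M_e\|T(Z_e))\le C\|\alpha_e\|_\infty^2\le CD(\nu_e\|P_s).
\]
The first inequality follows from $D\le\chi^2$ in the first case, and from $D\le\log(1/p_0)$ in the second. The last inequality is Pinsker's. By the chain rule, $\sum_e\E D(\nu_e\|P_s)=\sd_s(Z)$. \qed

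\section{The algorithm and the thresholds: Technical proofs}

\subsection{Proof of Proposition~\ref{prop:weak}}\label{app:weak}

We may assume that $D\ge8$. In this proof $C$ may depend on $D$, but not on $K$. We describe one step, which passes from sites to cubes of side $K$ and halves $\eps$.

Let $\xi_{xy}=\psi_x^{-1}X_{xy}\psi_y$. Write $X_{x\to y}$ and $\xi_{x\to y}$ for the products along the path from $x$ to $y$ that changes the coordinates in increasing order. Let $\Pi$ be a nearest-point projection onto $\mathbb G$.

\emph{The step.} In each cube $Q$ centered at a point of $K\Z^d$, choose a root $z\in Q$ minimizing
\[
\avg_{x,y\in Q}\|X_{x\to z}^{-1}X_{x\to y}X_{y\to z}-I\|,
\]
breaking ties uniformly at random. For $x\in Q$ put $f_x=X_{x\to z}$ and $a_x=f_x^{-1}\psi_x$. Orient each pair of adjacent cubes $(Q,Q')$ by a fair coin, and let $x\mapsto x'$ be the translation from $Q$ to $Q'$. Define
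\[
\psi'_Q=\Pi\Big(\avg_{x\in Q}a_x\Big),\qquad X'_{QQ'}=\Pi\Big(\avg_{x\in Q}f_x^{-1}X_{x\to x'}f_{x'}\Big),\qquad X'_{Q'Q}=(X'_{QQ'})^{-1}.
\]
The new system has the same symmetries as the old one, and its range of dependence is at most $D$.

\emph{First-order bounds.} Let $\Sigma$ be the sum of $\|\xi_e-I\|$ over the edges inside $Q\cup Q'$. Each edge lies on the path from $x$ to $y$ for a fraction at most $K^{1-d}$ of the pairs $x,y\in Q$. Hence $\avg_{x,y}\|\xi_{x\to y}-I\|\le K^{1-d}\Sigma$. Averaging over $z$ shows that the minimum above is at most $3K^{1-d}\Sigma$.

Since $f_x^{-1}X_{x\to y}f_y=a_x\xi_{x\to y}a_y^{-1}$, it follows that $\avg_{x,y}\|a_x-a_y\|\le4K^{1-d}\Sigma$. Also $\|a_x-a_y\|\le2\Sigma$ for all $x,y\in Q$. Put $\tilde a_x=(\psi'_Q)^{-1}a_x$, and likewise in $Q'$. Then each of
\begin{equation}\label{eq:three}
\|\tilde a_x-I\|,\qquad\|\xi_{x\to x'}-I\|,\qquad\|\tilde a_{x'}-I\|
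\end{equation}
has average at most $CK^{1-d}\Sigma$ and maximum at most $C\Sigma$ over $x\in Q$. In particular,
\begin{equation}\label{eq:stage}
\avg_{x\in Q}\E\|\psi_x-f_x\psi'_Q\|\le CK\sqrt\eps .
\end{equation}
The new error $\xi'=(\psi'_Q)^{-1}X'_{QQ'}\psi'_{Q'}$ is a point of $\mathbb G$ nearest to $\avg_x\tilde a_x\xi_{x\to x'}\tilde a_{x'}^{-1}$. Therefore
\begin{equation}\label{eq:newerror}
\|\xi'-I\|\le2\Big\|\avg_{x\in Q}\tilde a_x\xi_{x\to x'}\tilde a_{x'}^{-1}-I\Big\| .
\end{equation}

\emph{The case $d=2$.} By \eqref{eq:three} and \eqref{eq:newerror}, $\|\xi'-I\|\le C\Sigma/K$. Since $\mathbb G$ is finite, $\xi'=I$ unless at least $cK$ edges have $\xi_e\ne I$. For large $K$, two of these edges are at distance greater than $D$. Hence $\E\|\xi'-I\|^2\le C_K\eps^2\le\eps/2$.

\emph{The case $d\ge3$.} Now $\psi'_Q$ is a polar factor of $\avg_xa_x$, so $\avg_x\tilde a_x$ is Hermitian. The Hermitian part of $V-I$, for $V$ unitary, is $-\frac12(V-I)^*(V-I)$. Hence $\|\avg_x\tilde a_x-I\|\le CK^{1-d}\Sigma^2$, and the same holds in $Q'$. Expanding the products in \eqref{eq:newerror} gives
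\[
\|\xi'-I\|\le2\Big\|\sum_ep_e(\xi_e-I)\Big\|+CK^{1-d}\Sigma^2 .
\]
Here $p_e\le K^{1-d}$ is the fraction of the straight paths $x\to x'$ that use $e$, and $\sum_ep_e=K$.

By reflection symmetry, $\xi_e$ and $\xi_e^{-1}$ have the same law. So $\E\xi_e$ is Hermitian, and $\|\E\xi_e-I\|\le C\eps$. By finite range of dependence, the linear term has second moment at most $CK^{2-d}\eps+CK^2\eps^2$.

Expand $\E\Sigma^4$ as a sum over quadruples of edges. At most $CK^d$ quadruples do not split into independent groups, and each contributes at most $C\eps$. Each of the others contributes at most $C\eps^{3/2}$. Altogether,
\[
\E\|\xi'-I\|^2\le CK^{2-d}\eps+C_K\eps^{3/2}\le\eps/2,
\]
on choosing first $K$ large and then $\eps_0$ small.

\emph{Iteration.} Repeat the step $k$ times, and let $f_x^{(k)}$ be the ordered product of the factors $f$ attached to $x$ and to the successive cubes containing it. The errors \eqref{eq:stage} form a geometric series, and so do the running times. \qed

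\subsection{Proof of Theorem~\ref{thm:C}}\label{app:thresholds}

The upper bound on $\chi_{uv}$ follows from \eqref{eq:wired}, as in Theorem~\ref{thm:A}(a).

For the lower bound, fix distant $u$ and $v$. Run the construction of Theorem~\ref{thm:A}(b) on $\Z^d$ up to stage $k$, translated by an independent uniform vector modulo $K^k\ell$. The bounds that held on average over a cube now hold at each fixed vertex, so
\[
\E\big\|m_u(\theta)-m_u(\sigma^x)f_x^{(k)}\psi_Q^{(k)}\big\|\le C\sqrt\beta ,
\]
and likewise at $v$. As $k\to\infty$, the two vertices belong to the same cube $Q$ with probability tending to one, and then $\psi_Q^{(k)}$ cancels. By \eqref{eq:wired}, the minimal mean square error $1-\chi_{uv}$ is at most $1-q_0^2+C\sqrt\beta$. Let $|u-v|\to\infty$, then $\beta\to0$, and then $t_0\uparrow t$. The statements about $t_c$ follow from these bounds and Theorem~\ref{thm:A}.

Now let $G=\{\pm1\}$ with outlier noise. Our $t$ is the parameter called $\delta$ in \cite{El21}. The threshold $\tilde\delta_c$ is the infimum of the levels at which $\liminf_{|u-v|\to\infty}\E|\E[\theta_u\theta_v\mid Y]|>0$. It equals $t_c$ by the bounds just proved.

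To define $\delta_c$, one observes in addition $Y'_{uv}=\sqrt{\eta/|\Lambda_n|}\,\theta_u\theta_v+W_{uv}$ for all pairs in $\Lambda_n$, with independent standard normal $W_{uv}$. Then $\delta_c$ is the infimum of the levels at which
\[
\avg_{u,v\in\Lambda_n}\E\big[\E[\theta_u\theta_v\mid Y_{\Lambda_n},Y']^2\big]
\]
stays positive as $n\to\infty$ and then $\eta\to0$. Theorem~\ref{thm:A}(b) gives $\delta_c\le t_c$.

Conversely, suppose that $q(t)=0$. The last display equals $\E(\avg_u\theta_u\sigma_u)^2$, where $\sigma$ is a posterior sample given $(Y_{\Lambda_n},Y')$. Let $\mathcal G$ consist of $Y_{\Lambda_n}$ and the labels of the vertices having a coordinate divisible by a large integer $M$. Put $\mu_u=\E[\theta_u\mid\mathcal G]$. Since $q(t)=0$, we have $\avg_u\E|\mu_u|\to0$ as $n\to\infty$ and then $M\to\infty$.

Given $\mathcal G$, the remaining labels split into independent groups of size at most $M^d$. So, for fixed signs $(z_u)$, the variable $\avg_u(\theta_u-\mu_u)z_u$ is conditionally sub-Gaussian with variance proxy $CM^d/|\Lambda_n|$. The capacity bound gives $I(\theta;\sigma\mid\mathcal G)\le I(\theta;Y'\mid\mathcal G)\le C\eta|\Lambda_n|$. By the Donsker--Varadhan inequality,
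\[
\E\Big|\avg_u(\theta_u-\mu_u)\sigma_u\Big|\le C\sqrt{M^d\big(\eta+1/|\Lambda_n|\big)} .
\]
Letting $n\to\infty$, then $\eta\to0$, and then $M\to\infty$, we get $\E|\avg_u\theta_u\sigma_u|\to0$. Hence $\delta_c\ge t_c$. \qed

\end{document}
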